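\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{color}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\defn}[1]{\emph{\color{blue}#1}}

\title[Few vertices or small dimension]{Extension complexity of polytopes with few vertices or small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when, and by how much, the extension complexity of a $d$-polytope is smaller than its number $n$ of vertices. For $n=d+1+\alpha$, we show that the difference is always witnessed by $O(\alpha^2)$ vertices. This extends to every $\alpha$ the structure found by Padrol for $n=d+4$. We also show that extension complexity exactly $n$ occurs in dimension polylogarithmic in $n$. For fixed $d$ and large $n$, we prove that the largest extension complexity lies between $n^{1-4/\sqrt d}$ and $n^{1-\varepsilon_d}$ for some $\varepsilon_d>0$, and that for polygons it is $\Theta(\sqrt n)$.
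\end{abstract}

\maketitle

\section{Introduction}

An \defn{extension} of a polytope $P$ is a polytope that has $P$ as an affine image. The least number of facets of an extension is the \defn{extension complexity} $\xc(P)$. A polytope with $n$ vertices is an image of a simplex, so $\xc(P)\le n$. This paper is about the cases of equality in this bound, and about how far it can be improved when the dimension is fixed. By polarity, all our results also hold with facets in place of vertices.

Our starting point is a paper of Padrol~\cite{Pad16}. He classified the $d$-polytopes with $d+4$ vertices by extension complexity. He also proved that generic $d$-polytopes with $n$ vertices satisfy
\begin{equation}\label{eq:padrol}
\xc(P)\ge 2\sqrt{d(n-1)}-d+1,
\end{equation}
and recorded as open, for $d\ge3$, whether $\xc(P)=n$ is possible for every $n$. We extend the structural part of the classification to any number of vertices, raise the exponent of $n$ in~\eqref{eq:padrol}, and answer the question negatively in every dimension.

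The results are stated in the next two subsections. They are proved in Sections~\ref{sec:few}, \ref{sec:lower} and~\ref{sec:upper}, which share only the conventions of Section~\ref{sec:conv}.

\subsection{Beyond $d+4$ vertices}

In Padrol's classification, every optimal extension can be taken to be an iterated pyramid over a member of a finite list of combinatorial types. We show that this persists for $d+1+\alpha$ vertices, for every~$\alpha$. For a set $W$ of vertices, let $S_W$ consist of the rows of the slack matrix indexed by $W$, and let $\rk_+$ denote the nonnegative rank.

\begin{theorem}\label{thm:core}
Let $P$ be a $d$-polytope with $n=d+1+\alpha$ vertices, $\alpha\ge1$. Then
\[
n-\xc(P)=\max_W\bigl(|W|-\rk_+(S_W)\bigr),
\]
where $W$ ranges over the sets of at most $2\alpha^2+3\alpha$ vertices. Moreover, $P$ has an extension with $\xc(P)$ facets that is an iterated pyramid over a polytope with at most $2\alpha^2+3\alpha$ facets.
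\end{theorem}

Unlike the result for $\alpha=3$, this is not an explicit list. It is nevertheless enough to compute $\xc(P)$, and to count the exceptions in the first case left open in~\cite{Pad16}.

\begin{corollary}\label{cor:core}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item If no set of at most $2\alpha^2+3\alpha$ vertices of $P$ is affinely dependent, then $\xc(P)=d+1+\alpha$.
\item For fixed $\alpha$, the extension complexity of a $d$-polytope given by $d+1+\alpha$ rational vertices is computable in polynomial time.
\item The number of combinatorial types of $d$-polytopes with $d+5$ vertices that have a realization with $\xc(P)<d+5$ is $2^{\Theta(d)}$.
\end{enumerate}
\end{corollary}

For comparison, the number of all types with $d+5$ vertices is super-exponential~\cite{Pad13}.

How many vertices can a $d$-polytope with $\xc(P)=n$ have? The bound~\eqref{eq:padrol} allows $n=d+O(\sqrt d)$, and neighborly polytopes allow $n$ of order $d^2$~\cite{FKPT}. Kwan, Sauermann and Zhao~\cite{KSZ} obtained $\xc(P)=n^{1-o(1)}$ in dimension $n^{o(1)}$, and asked whether $\xc(P)=n$ is possible in such dimensions. Much smaller dimensions suffice.

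\begin{theorem}\label{thm:exact}
There is a constant $C$ such that, for all large $n$ and all $d$ with $(\log n)^C\le d<n$, there is a $d$-polytope with $n$ vertices and extension complexity $n$.
\end{theorem}

\subsection{Polytopes of fixed dimension}

Let $M(d,n)$ be the largest extension complexity of a $d$-polytope with $n$ vertices. For fixed $d$, the best lower bounds so far have order $\sqrt n$ \cite{FRT,Pad16}. This is the true order for random polytopes inscribed in a sphere and for all polygons inscribed in a circle~\cite{KSZ}, which led Kwan, Sauermann and Zhao to the tentative conjecture that $M(d,n)=O(\sqrt n)$ for every $d$. The conjecture fails for $d\ge54$.

\begin{theorem}\label{thm:lower}
Fix integers $\gamma\ge1$ and $d\ge(4\gamma+1)(2\gamma+2)$. For all large $n$ there is a rational simplicial $d$-polytope $P$ with $n$ vertices and
\[
\xc(P)=\Omega\bigl(n^{\gamma/(\gamma+1)}/\log^3 n\bigr).
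\]
In particular, $M(d,n)\ge n^{1-4/\sqrt d}$ for every $d\ge2$ and all large $n$.
\end{theorem}

In the plane the conjecture holds, so that~\eqref{eq:padrol} has the right order. This settles the problem of Fiorini, Rothvo{\ss} and Tiwary~\cite{FRT} on polygons. The previous upper bound was Shitov's $147n^{2/3}$~\cite{Shi}. Recently Black, Hertrich, Kober and Loho~\cite{BHKL} obtained $O(\sqrt n)$ for virtual extension complexity, a relaxation of $\xc$.

\begin{theorem}\label{thm:polygon}
Every $n$-gon has extension complexity $O(\sqrt n)$. Hence $M(2,n)=\Theta(\sqrt n)$.
\end{theorem}

For $d\ge3$ it was asked in~\cite{KSZ} whether $M(d,n)=o(n)$. We obtain a power saving.

\begin{theorem}\label{thm:upper}
For every $d\geq 2$ there is an $\varepsilon_d>0$ such that $M(d,n)\le n^{1-\varepsilon_d}$ for all large $n$.
\end{theorem}

Thus the growth exponent of $M(d,n)$ is $1/2$ for $d=2$, is smaller than $1$ for every $d$, and tends to $1$ with $d$. We do not determine it for any $d\ge3$. Our $\varepsilon_d$ comes from Ramsey's theorem and is far smaller than $4/\sqrt d$.

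\subsection{Generating families}\label{sec:conv}

For a finite set $X\subset\RR^d$, let $\cC(X)\subseteq\RR^X$ be the cone of restrictions to $X$ of the affine functions that are nonnegative on $X$. A \defn{generating family} is a set of nonnegative vectors in $\RR^X$, called \defn{generators}, whose positive hull contains $\cC(X)$. Let $\xc(X)$ be the least size of such a family. If $V$ is the vertex set of $P$, then $\cC(V)$ is the positive hull of the columns of the slack matrix, and Yannakakis' theorem~\cite{Yan} says that $\xc(P)=\xc(V)$. We use three elementary facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} If $c\in\cC(X)$ and $c(x)>0$, then every generating family contains an $f$ with $x\in\supp f\subseteq\supp c$.
\item\label{G2} We have $\xc(X)\le|X|$, and $\xc(X\cup X')\le\xc(X)+\xc(X')$ for disjoint $X,X'$.
\item\label{G3} The condition $\xc(X)\le N$ is closed under limits of $n$-point configurations.
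\end{enumerate}

For \ref{G3}, let $X_t\to X$, normalize the generators of $X_t$ to have sum $1$, and pass to a subsequence along which they converge. Every element of $\cC(X)$ is a limit of elements of $\cC(X_t)$, obtained by adding small constants, and their coefficients stay bounded.

\section{Polytopes with few vertices}\label{sec:few}

\subsection{Reduction to a bounded set of vertices}

Let $P$ be a $d$-polytope whose vertex set $V$ has size $n=d+1+\alpha$. Its \defn{Gale transform} is a spanning family $(g_v)_{v\in V}$ in $\RR^\alpha$ whose linear dependences are exactly the restrictions to $V$ of affine functions~\cite[Lecture~6]{Zie}.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Put $k=n-\xc(P)$. Adding unit vectors to a factorization of $S_W$ gives $\xc(P)\le\rk_+(S_W)+n-|W|$. So the maximum is at most $k$. If $k=0$, it is attained by $W=\emptyset$, and the simplex is the required extension. Assume $k\ge1$, and fix a generating family of size $n-k$.

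By minimality, each generator is used in some column of the slack matrix. A facet has at least $d$ vertices, so each generator has support of size at most $\alpha+1$.

The vectors $g_v$ span $\RR^\alpha$ and sum to zero, so they positively span. By Steinitz's theorem, they contain a positively spanning subfamily indexed by a set $Z$ with $|Z|\le2\alpha$. For $v\notin Z$, writing $-g_v$ as a nonnegative combination of this subfamily gives an element of $\cC(V)$ that is positive at $v$ and supported on $Z\cup\{v\}$. By \ref{G1} there is a generator $f_v$ with
\[
v\in\supp f_v\subseteq Z\cup\{v\}.
\]
These $n-|Z|$ generators are distinct, so only $|Z|-k$ others remain. Let $W$ be the union of $Z$ and the supports of the remaining generators. Then
\[
|W|\le2\alpha+(2\alpha-1)(\alpha+1)<2\alpha^2+3\alpha.
\]

Let $v\notin W$. Then $f_v$ is the only generator that is positive at $v$. Every other vertex $z$ is the unique zero of some element of $\cC(V)$, so $f_v(z)=0$ by \ref{G1}. Hence the $n-|W|$ generators $f_v$ with $v\notin W$ vanish on $W$. The rest show that $\rk_+(S_W)\le|W|-k$, which proves the formula.

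For a point $p$, let $\sigma(p)$ be its vector of facet slacks. Put $m=|W|-k$, and choose nonzero vectors $U_1,\dots,U_m\ge0$ whose positive hull contains $\sigma(w)$ for all $w\in W$. Then
\[
Q=\Bigl\{(p,\lambda)\in\RR^d\times\RR^m_{\ge0}:\ \sigma(p)=\sum_j\lambda_jU_j\Bigr\}
\]
is a polytope with at most $m$ facets. Its projection contains $W$ and lies in $P$. The $(n-|W|)$-fold pyramid over $Q$, with the apices sent to $V\setminus W$, is an extension of $P$ with at most $n-k$ facets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:core}]
(1) If $W$ is affinely independent, then $S_W$ has rank $|W|$.

(2) There are at most $n^{\alpha+1}$ facets and polynomially many sets $W$. For fixed $m$, one can decide in polynomial time whether a rational matrix has nonnegative rank at most $m$~\cite{AGKM}.

(3) There are $2^{\Omega(d)}$ types of $(d-4)$-polytopes with $d-1$ vertices~\cite{Fusy}. The join of any of them with a triangular prism is a $d$-polytope with $d+5$ vertices, and has $\xc\le 5+(d-1)$ by \ref{G2}. Each type of join arises in at most $(d+5)^6$ ways. This gives the lower bound.

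For the upper bound, let $\xc(P)<d+5$, and take $W$ and $U_1,\dots,U_m$ as above, so that $m<|W|=O(1)$. We claim that $\rk S_W<m$. Otherwise each $U_j$ is a linear combination of the $\sigma(w)$. Some positive combination of the facet slacks is constant, so the coefficients of this linear combination have positive sum. Hence $U_j$ is a positive multiple of $\sigma(p_j)$ for some $p_j\in P$. Then $W\subseteq\conv\{p_1,\dots,p_m\}\subseteq P$. As $W$ consists of vertices, $|W|\le m$, a contradiction.

So $\rk S_W\le|W|-2$, and $W$ supports two independent affine dependences. Equivalently, the Gale vectors $g_v\in\RR^4$ with $v\notin W$ lie in a plane $L$. The type of $P$ is determined by the signs of the $4\times4$ minors of the Gale transform. A minor with three or more columns outside $W$ vanishes. A minor with two such columns is $\det_L(g_v,g_{v'})$ times a constant that depends on the other two columns. A minor with one such column is $\det_L(g_v,e)$, where $e\in L$ depends on the other three.

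Thus the type is determined by $O(1)$ signs together with the orientations of a planar configuration of $d+O(1)$ vectors, of which $O(1)$ are marked. List these vectors by slope. For each one, record its mark, whether it is zero, its half-plane, and whether its slope equals the previous one. There are $2^{O(d)}$ such records.
\end{proof}

\subsection{Extension complexity equal to the number of vertices}

We combine Reed--Solomon codes with the unique disjointness matrix, which is familiar from~\cite{FMPTW}. Let $n$ be large, let $w=\lceil\log_2n\rceil$, and let $p$ be a prime in $[w^6,2w^6]$. Let $X$ be a set of $n$ polynomials over $\FF_p$ of degree less than $w$. Two of them agree at fewer than $w$ points.

Choose independently uniform points $i_1,\dots,i_w\in\FF_p$ and sets $S_1,\dots,S_w\subseteq\FF_p$, where each element enters each set independently with probability $1/w$. Say that $x\in X$ is \defn{hit} at step $t$ if $x(i_t)\in S_t$. Let $h(x)$ be the number of hits, and put $\varphi=(1-h)^2$. We write $\Pr_x$ for probability conditioned on $h(x)=0$, an event of probability at least $1/4$.

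\begin{lemma}\label{lem:hit}
Every $A\subseteq X$ with $|A|\ge p^2$ contains an $x$ with
\[
\Pr\nolimits_x[\varphi>0\text{ on }A]\le|A|^{-1/7}.
\]
\end{lemma}

\begin{proof}
Let $L=\lfloor\log_p|A|\rfloor$, so that $2\le L\le w$ and $p^L\le|A|\le p^{3L/2}$. For $t\le L$, let $A_t(x)$ be the set of members of $A$ that agree with $x$ at $i_1,\dots,i_{t-1}$ and are not hit after step $t$. Call $A_t(x)$ \defn{wide} if its members take more than $w^2$ values at $i_t$.

The set $A_t(x)$ does not depend on $S_t$. If it is wide, then under $\Pr_x$ one of its members is hit at step $t$, except with probability at most $(1-1/w)^{w^2}\le e^{-w}$. That member is hit exactly once, so it is a zero of $\varphi$.

Let $G$ be the set of $x\in A$ with $h(x)=0$ for which no $A_t(x)$ is wide. Consider the strings $(x(i_1),\dots,x(i_L))$ with $x\in G$. Each prefix has at most $w^2$ continuations, because $A_t(x)$ contains all members of $G$ with the same first $t-1$ entries as $x$. So there are at most $w^{2L}$ strings. By Cauchy--Schwarz, $|G|^2$ is at most $w^{2L}$ times the number of ordered pairs in $A$ with equal strings. Therefore
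\[
\EE|G|^2\le w^{2L}\bigl(|A|+|A|^2(w/p)^L\bigr)\le2|A|^2p^{-L/2}\le2|A|^{5/3}.
\]
The average of $\Pr_x[\varphi>0\text{ on }A]$ over $x\in A$ is thus at most
\[
we^{-w}+4\,\EE|G|/|A|\le n^{-1}+4\sqrt2\,|A|^{-1/6}\le|A|^{-1/7}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Fix an injection $\tau\colon X\to\RR$. Consider the functions $F\tau^j$ on $X$, where $0\le j\le4p^2$ and $F$ is a real polynomial of degree at most $28$ in the $p^2$ indicators of the conditions $x(i)=a$. They span a space of dimension $O(p^{58})$, which is polylogarithmic in $n$. Enlarge it to a space $\cL\subseteq\RR^X$ of dimension $d+1$, and embed $X$ in $\RR^d$ so that $\cL$ is the space of affine functions. The function $(\tau-\tau(x))^2$ shows that each $x$ is a vertex of the $d$-polytope $\conv X$.

Suppose that there are fewer than $n$ generators. Let $W$ be the set of $x$ such that no generator has support $\{x\}$. Let $\mathcal F$ be the set of generators with support of size at least two. Then $|\mathcal F|<|W|$.

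For $f\in\mathcal F$, start from $\supp f$ and repeatedly remove the point given by Lemma~\ref{lem:hit}, until fewer than $p^2$ points remain. Call the remaining points \defn{exceptional} for $f$. Let $\Phi_x$ be the product of $14$ independent copies of $\varphi$, each drawn from $\Pr_x$. If $x$ was removed from a set of size $i$, then $\Phi_x>0$ on $\supp f$ with probability at most $i^{-2}$. Hence
\begin{equation}\label{eq:mass}
\sum_{\substack{x\in\supp f\\ \text{not exceptional}}}\Pr[\Phi_x>0\text{ on }\supp f]\le\sum_{i\ge p^2}i^{-2}<\frac12.
\end{equation}

At least half of the points $x\in W$ are exceptional for at most $2p^2$ generators. Fix such an $x$, and choose a point $x'\ne x$ in the support of each of these generators. The function $\Phi_x\prod_{x'}(\tau-\tau(x'))^2$ lies in $\cC(X)$ and is positive at $x$. By \ref{G1}, there is an $f\in\mathcal F$ such that $x$ is a non-exceptional point of $\supp f$ and $\Phi_x>0$ on $\supp f$. So the terms of~\eqref{eq:mass} belonging to $x$, summed over $f$, add up to at least $1$. This gives $|W|/2\le|\mathcal F|/2$, a contradiction.
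\end{proof}

\section{Lower bounds in fixed dimension}\label{sec:lower}

Fix $\gamma\ge1$ and put $m=4\gamma+1$. All constants in this section depend only on $\gamma$. For
\[
z=(x,y)\in U=[0,1]^{4\gamma}\times[0,1],\qquad \omega=(a,b)\in\Omega=[0,1]^{4\gamma}\times[-m,2],
\]
put $u(z,\omega)=y-a\cdot x-b$. We will show that, on $n$ random points of $U$, many generators are needed for the quadratic polynomials $u(\cdot,\omega)^2$.

For a Borel set $B\subseteq\Omega$ and $|t|\le1$, let
\[
G^B_t(z)=\vol\{a\in[0,1]^{4\gamma}:(a,\,y-a\cdot x-t)\in B\}.
\]
This measures the hyperplanes $\omega\in B$ with $u(z,\omega)=t$.

\subsection{Comparing two distances}

We first prove that a product set $A\times B$ with many pairs at $u=s$ also has many pairs at smaller values of $u$. This is a corruption inequality in the spirit of Razborov~\cite{Raz}. Its analytic input is the classical fact that projections gain smoothness; see~\cite{PS}.

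\begin{lemma}\label{lem:1d}
Let $\rho,\kappa\colon\RR\to[0,1]$ have compact support and $\gamma$ weak derivatives in $L^1$. For $s>0$ and $|t|\le s$,
\[
\int\rho(v+s)\kappa(v)\,dv\le C\int\rho(v+t)\kappa(v)\,dv+Cs^\gamma\bigl(\|\rho^{(\gamma)}\|_1+\|\kappa^{(\gamma)}\|_1\bigr).
\]
\end{lemma}

\begin{proof}
Partition $\RR$ into intervals $I$ of length $s$, and put $I^*=I+[-s,s]$. By Taylor's formula, $\rho$ and $\kappa$ differ on $I^*$ from polynomials $P$ and $Q$ of degree less than $\gamma$ by at most
\[
e_I=(3s)^{\gamma-1}\int_{I^*}\bigl(|\rho^{(\gamma)}|+|\kappa^{(\gamma)}|\bigr).
\]
A product of nonzero polynomials is nonzero. So rescaling and compactness give a constant $C_0$ with
\[
s\max_{I^*}|P|\max_{I^*}|Q|\le C_0\int_I|P(v+t)Q(v)|\,dv.
\]
If $e_I\le1$, then $|P|,|Q|\le2$ on $I^*$, and replacing $\rho,\kappa$ by $P,Q$ changes a product by at most $3e_I$. Hence
\[
\int_I\rho(v+s)\kappa(v)\,dv\le C_0\int_I\rho(v+t)\kappa(v)\,dv+3(C_0+1)se_I.
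\]
This is also true if $e_I>1$, since the left side is at most $s$. Now sum over $I$.
\end{proof}

\begin{lemma}\label{lem:corr}
There is a constant $C_1\ge1$ such that, for all Borel sets $A\subseteq U$ and $B\subseteq\Omega$ and all $|t|\le s\le1$,
\[
\int_AG^B_s\le C_1\int_AG^B_t+C_1s^\gamma.
\]
\end{lemma}

\begin{proof}
Let $F$ be a bounded Borel function of bounded support on $\RR^{2\gamma}\times\RR$, and put $F_a(v)=\int F(x,v+a\cdot x)\,dx$. Then $\widehat{F_a}(\theta)=\widehat F(-\theta a,\theta)$. The substitution $a\mapsto-\theta a$ has Jacobian $\theta^{2\gamma}$, so Plancherel's theorem gives
\begin{equation}\label{eq:smooth}
\int_{\RR^{2\gamma}}\|F_a^{(\gamma)}\|_2^2\,da=(2\pi)^{2\gamma}\|F\|_2^2.
\end{equation}

Split $x=(x_1,x_2)$ and $a=(a_1,a_2)$ into halves of dimension $2\gamma$. For fixed $a_1,x_2\in[0,1]^{2\gamma}$ put
\begin{align*}
\rho(v)&=\int\mathbf 1_A(x_1,x_2,v+a_1\cdot x_1)\,dx_1,\\
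\kappa(v)&=\int\mathbf 1_B(a_1,a_2,v-a_2\cdot x_2)\,da_2.
\end{align*}
The substitution $y=v+t+a_1\cdot x_1$ shows that
\[
\int_AG_t^B=\iint\Bigl(\int\rho(v+t)\kappa(v)\,dv\Bigr)\,da_1\,dx_2.
\]
Both $\rho$ and $\kappa$ take values in $[0,1]$ and are supported in a fixed bounded interval. Apply~\eqref{eq:smooth} to $\rho$ with $x_2$ fixed, and to $\kappa$ with $a_1$ fixed. By Cauchy--Schwarz, the average of $\|\rho^{(\gamma)}\|_1+\|\kappa^{(\gamma)}\|_1$ over $(a_1,x_2)$ is $O(1)$. Integrating Lemma~\ref{lem:1d} finishes the proof.
\end{proof}

\subsection{Random points}

Let $X$ consist of $n$ independent uniform points of $U$, and put $s=n^{-1/(\gamma+1)}$, so that $ns^\gamma=1/s$. For a finite set $A\subset U$ let
\[
B_t(A)=\{\omega\in\Omega:|u(z,\omega)|>t\text{ for all }z\in A\}.
\]
We pass from Lemma~\ref{lem:corr} to $X$ with the fingerprint method of Kleitman and Winston~\cite{KW}.

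\begin{lemma}\label{lem:sample}
With probability tending to $1$, for all $A\subseteq X$ and all powers of two $t\in[1/n,s]$,
\[
\sum_{z\in A}G_s^{B_t(A)}(z)=O\bigl(t^{-1}\log^2n\bigr).
\]
\end{lemma}

\begin{proof}
Let $p\in[1/n,1]$ be a power of two. For a finite set $S\subset U$, define
\[
\bar G_S(z)=\frac1{2t}\int_{-t}^tG^{B_t(S)}_{t'}(z)\,dt'=\frac{\vol\bigl(B_t(S)\setminus B_t(S\cup\{z\})\bigr)}{2t},
\]
and let $E(S)$ be the set of $z\in U$ with $\bar G_S(z)\le p$ and $G_s^{B_t(S)}(z)\ge2C_1p$. Average Lemma~\ref{lem:corr} over $[-t,t]$, with $E(S)$ in the role of $A$. The first term on the right is at most half of the left side, so $\int_{E(S)}G_s^{B_t(S)}\le2C_1s^\gamma$. Hence $\vol E(S)\le s^\gamma/p$.

Fix the indices of a subset $S$ of the sample, and condition on these points. The number of other sample points in $E(S)$ is binomial, with mean $\mu\le1/(sp)$. It exceeds $2\mu+\lambda$ with probability at most $e^{-\lambda}$. Take $\lambda=3(|S|+1)\log n$ and a union bound over $S$, $t$ and $p$. With probability tending to $1$, all of them satisfy
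\begin{equation}\label{eq:cont}
|X\cap E(S)|=O\bigl(1/(sp)+(|S|+1)\log n\bigr).
\end{equation}

Given $A$, $t$ and $p$, start from $S=\emptyset$ and add points $z\in A$ with $\bar G_S(z)>p$ as long as possible. Each step reduces $\vol B_t(S)$ by more than $2tp$, so the process stops with $|S|=O(1/(tp))$. Since $B_t(A)\subseteq B_t(S)$, every $z\in A$ with $G_s^{B_t(A)}(z)\ge2C_1p$ lies in $E(S)$. By~\eqref{eq:cont} there are $O(\log n/(tp))$ such points. Multiply by $4C_1p$ and sum over the $O(\log n)$ values of $p$. The points with $G_s^{B_t(A)}(z)<4C_1/n$ contribute only $O(1)$ more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $X$ as in Lemma~\ref{lem:sample}. Embed it in dimension $m(m+3)/2=(4\gamma+1)(2\gamma+2)$ by the monomials of degrees one and two. Almost surely the convex hull is full-dimensional, and the functions $\|z-z_0\|^2$ show that it has $n$ vertices.

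Let $f_1,\dots,f_N$ be a generating family, with $\max f_j=1$, and put
\[
g_j(\omega)=\min\{u(z,\omega)^2/f_j(z):z\in\supp f_j\}.
\]
In any representation of $u(\cdot,\omega)^2$, the coefficient of $f_j$ is at most $g_j(\omega)$. So $u^2\le\sum_jf_jg_j$. Evaluate this at $\omega(z,a)=(a,\,y-a\cdot x-s)$, where $u=s$, to get
\begin{equation}\label{eq:test}
ns^2\le\sum_{j=1}^N\ \sum_{z\in X}\int_{[0,1]^{4\gamma}}f_j(z)\,g_j(\omega(z,a))\,da.
\end{equation}

Fix $j$. Since $g_j=O(1)$, the points with $f_j(z)\le n^{-2}$ contribute $O(1/n)$. Split the others into $O(\log n)$ sets $A$, on each of which $f_j$ varies by a factor of at most two. Put $\delta(\omega)=\min_{z\in A}|u(z,\omega)|$. For $z\in A$ and $\omega=\omega(z,a)$ we have $\delta(\omega)\le s$, and
\[
f_j(z)g_j(\omega)\le2\delta(\omega)^2\le\frac8{n^2}+8\sum_tt^2\,\mathbf 1_{B_t(A)}(\omega),
\]
where $t$ runs over the powers of two in $[1/n,s]$. By Lemma~\ref{lem:sample}, the set $A$ contributes $O(1/n+\sum_tt\log^2n)=O(s\log^2n)$. So~\eqref{eq:test} gives $ns^2=O(Ns\log^3n)$, which is the claimed bound on $N$.

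Larger dimensions are reached by taking pyramids, as a face has no larger extension complexity than the polytope. By \ref{G3}, a small perturbation makes the polytope rational and simplicial and keeps the bound. Finally, if $d\ge20$ and $\gamma$ is as large as possible, then $d<(4\gamma+5)(2\gamma+4)\le16(\gamma+1)^2$, so $1/(\gamma+1)<4/\sqrt d$. For $d<20$ the last assertion follows from~\eqref{eq:padrol}.
\end{proof}

\section{Upper bounds in fixed dimension}\label{sec:upper}

By \ref{G2}, it suffices to find a large subset $Y$ of the vertices with $\xc(Y)$ much smaller than $|Y|$, remove it, and repeat. We let distant parts of $Y$ share generators, an idea that is due to Shitov~\cite{Shi} and to Kwan, Sauermann and Zhao~\cite{KSZ}. We use it in the following form.

\begin{lemma}\label{lem:share}
Let $Z\subseteq Y$, and let $h_z$, $z\in Z$, lie in the positive hull of a family $\mathcal F\subset\RR^Y_{\ge0}$. Let $y_1,\dots,y_R$ be affine functions whose \defn{remainders}
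\[
y_i|_Y-\sum_{z\in Z}y_i(z)h_z
\]
are nonnegative. If a nonnegative combination $y$ of the $y_i$ is nonnegative on $Y$, then $y|_Y$ lies in the positive hull of $\mathcal F$ and these $R$ remainders.
\end{lemma}

\begin{proof}
The remainder is linear in $y$, and $y(z)\ge0$ for $z\in Z$.
\end{proof}

The work lies in choosing the entries of the shared generators so that the remainders are nonnegative.

\subsection{Polygons}

Let $\phi\colon\RR\to\RR$ be strictly convex and $C^1$. We identify a real number with the corresponding point of the graph. The height of $p$ above the tangent at $q$ is
\[
D(p,q)=\phi(p)-\phi(q)-\phi'(q)(p-q)=\int_q^p\bigl(\phi'(v)-\phi'(q)\bigr)\,dv.
\]
For an interval $I=[l,r]$ with $l<r$, put $\mu(I)=\phi'(r)-\phi'(l)$ and $\nu(I)=r-l$. We write $I<I'$ if $I$ lies to the left of $I'$. The integral formula gives
\begin{align}
D(p,r)&\le\mu(I)(r-p)\le\mu(I)\nu(I)&&\text{for }p\in I=[l,r],\label{eq:in}\\
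D(p,q)&\ge\mu(I')\nu(I'')&&\text{for }I'<I''\text{ inside }[q,p].\label{eq:gap}
\end{align}

\begin{lemma}\label{lem:select}
Every family of $t$ disjoint closed intervals has a subfamily of at least $\lfloor t/6\rfloor/3$ intervals with the following property. For any members $I_1<\dots<I_k$ with $k\ge2$, right endpoints $r_i$, and any points $p_i\in I_i$,
\begin{equation}\label{eq:cycle}
\prod_{i=1}^kD(p_i,r_i)\le D(p_1,r_k)\prod_{i=1}^{k-1}D(p_{i+1},r_i).
\end{equation}
\end{lemma}

\begin{proof}
Form $\lfloor t/6\rfloor$ disjoint windows of six consecutive intervals. An interval $I$ has type R, L or M if its window contains intervals $I',I''$ with, respectively,
\begin{itemize}
\item[(R)] $I<I'<I''$ and $\mu(I')\nu(I'')\ge\mu(I)\nu(I)$;
\item[(L)] $I'<I''<I$ and $\mu(I')\nu(I'')\ge\mu(I)\nu(I)$;
\item[(M)] $I''<I<I'$, $\mu(I')\ge\mu(I)$ and $\nu(I'')\ge\nu(I)$.
\end{itemize}

Every window contains an interval of one of these types. Indeed, let $I$ minimize $\mu\nu$ in the window. There are three intervals $K_1<K_2<K_3$ of the window on one side of $I$. If $I$ has neither type R nor type L, then
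\[
\mu(K_1)\nu(K_2)<\mu(K_1)\nu(K_1)\quad\text{and}\quad\mu(K_2)\nu(K_3)<\mu(K_3)\nu(K_3),
\]
so $K_2$ has type M.

Choose one such interval from each window, and keep those of the most frequent type. Each kept interval lies in its own window, so we can apply~\eqref{eq:in} and~\eqref{eq:gap} as follows.

For type R we get $D(p_i,r_i)\le D(p_{i+1},r_i)$ for $i<k$, and clearly $D(p_k,r_k)\le D(p_1,r_k)$.

For type L we get $D(p_{i+1},r_{i+1})\le D(p_{i+1},r_i)$ for $i<k$, and clearly $D(p_1,r_1)\le D(p_1,r_k)$.

For type M we get $D(p_{i+1},r_i)\ge\mu(I_i)\nu(I_{i+1})$, and the integral formula gives $D(p_1,r_k)\ge(r_1-p_1)\mu(I_k)$. The right side of~\eqref{eq:cycle} is then at least
\[
\mu(I_1)(r_1-p_1)\prod_{i=2}^k\mu(I_i)\nu(I_i),
\]
which is at least the left side by~\eqref{eq:in}.
\end{proof}

\begin{lemma}\label{lem:weights}
Every family of $t$ disjoint closed intervals has a subfamily $I_1,\dots,I_k$, with $k\ge t/324-O(1)$, such that the following holds. For any points $p_i$ in the interior of $I_i$ there are $u_1,\dots,u_k>0$ with
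\[
D(p_i,q)/u_i\le D(p_j,q)/u_j\qquad\text{for all $i,j$ and both endpoints $q$ of $I_i$}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:select}, and then apply its mirror image, with left endpoints, to the resulting subfamily.

The required inequalities are upper bounds for the differences $\log u_j-\log u_i$. Such a system is solvable unless it has a cycle of negative total weight. So it suffices to show the following: for any index set $J$ and any endpoints $q_i$ of $I_i$, the identity minimizes $\prod_{i\in J}D(p_{\pi(i)},q_i)$ among the permutations $\pi$ of $J$.

Let $\pi$ be a minimizer, and draw the chords from $q_i$ to $p_{\pi(i)}$. We claim that no two cross. Suppose that chords $qp'$ and $q'p$ cross at
\[
o=(1-\theta)q+\theta p'=(1-\theta')q'+\theta'p,
\]
where the combinations are of points in the plane. Computing the height of $o$ above the tangents at $q$ and $q'$ gives $\theta D(p',q)>\theta'D(p,q)$ and $\theta'D(p,q')>\theta D(p',q')$. Multiplying these shows that exchanging $p$ and $p'$ decreases the product, a contradiction.

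A nontrivial cycle of $\pi$ defines a closed polygon $p_i,q_i,p_{\pi(i)},q_{\pi(i)},\dots$ with vertices in convex position. It has no crossings, because each $p_i$ is next to $q_i$ on the graph. So it visits its vertices in cyclic order, in one of the two directions. In one direction all $q_i$ are right endpoints and $\pi$ sends each interval of the cycle to the next one. The other direction is the mirror image. By~\eqref{eq:cycle} or its mirror image, replacing the cycle by the identity does not increase the product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
In generic coordinates, the vertices of a polygon split into two sets that lie on the graphs of a strictly convex and a strictly concave $C^1$ function. We show that any large set of $n$ points on the graph of $\phi$ has a subset $Y$ with $|Y|=\Omega(n)$ and $\xc(Y)\le5\sqrt n$. Removing such subsets repeatedly gives a geometric series with sum $O(\sqrt n)$. The lower bound is~\eqref{eq:padrol}.

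Put $s=\lfloor\sqrt n\rfloor$, and form $s$ disjoint blocks of $s$ consecutive points. Enclose the blocks in the interiors of disjoint closed intervals. Let $Y$ be the union of the $k=\Omega(s)$ blocks selected by Lemma~\ref{lem:weights}. For $1\le a\le s$, apply that lemma to the $a$-th points of these blocks. Let $f_a\in\RR^Y$ have the values $u_i$ at these points and vanish elsewhere.

Fix a block $Z$, with interval $[l,r]$. For its $a$-th point $z$, put $h_z=f_a/f_a(z)$. Let $y_1,y_2,y_3$ be the heights above the tangent at $l$, the tangent at $r$ and the chord $lr$. All three remainders vanish on $Z$. Outside $Z$, the remainders of $y_1$ and $y_2$ are nonnegative by Lemma~\ref{lem:weights}. So is the remainder of $y_3$, because $y_3$ is negative on $Z$ and positive on $Y\setminus Z$.

Let $y$ be the slack function of an edge of $\conv Y$ with both ends in $Z$. It is positive at $l$ and $r$, and negative at the point where the two tangents meet. Evaluating at these three points shows that $y$ is a positive combination of $y_1,y_2,y_3$. By Lemma~\ref{lem:share}, the vectors $f_a$ and three remainders per block generate all these edges. Only $k$ other edges remain. Hence $\xc(Y)\le s+4k\le5\sqrt n$.
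\end{proof}

\subsection{Higher dimensions}

Put $r=d+1$ and homogenize, so that points become vectors of $\RR^r$ and affine functions become linear forms. By \ref{G3} we may assume that the point set is \defn{generic}, meaning that any $r$ of its vectors are independent.

The plan is to let a constant number of large clusters share generators, and then to iterate, as in Uhlig's mass production of Boolean circuits~\cite{Uhl}. We need the semi-algebraic same-type lemma~\cite{BH,FGLNP}. It states that for every semi-algebraic $K$-ary relation there is a $c>0$ such that any finite sets $X_1,\dots,X_K$ have subsets $X_i'$, with $|X_i'|\ge c|X_i|$, on whose product the relation is constant.

For single points in place of clusters, statements like the next one appear in the work of Bukh, Loh and Nivasch~\cite{BLN} and P\'or~\cite{Por}.

\begin{lemma}\label{lem:lac}
For all integers $r,M,K\ge2$ there is a $c>0$ with the following property. Every generic $X\subset\RR^r$ with $|X|\ge1/c$ has disjoint subsets $X_1,\dots,X_K$ of size at least $c|X|$, and there is a basis $\xi_1,\dots,\xi_r$ of linear forms with no zeros on these subsets, such that
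\begin{equation}\label{eq:lac}
|\xi_{j+1}/\xi_j|(x')\ge M\,|\xi_{j+1}/\xi_j|(x)
\end{equation}
whenever $j<r$, $x\in X_i$, $x'\in X_{i'}$ and $i<i'$.
\end{lemma}

\begin{proof}
Given vectors $a_1,\dots,a_{r-1}$ and $b_2,\dots,b_r$, put
\[
\xi_j(z)=\det(a_1,\dots,a_{j-1},z,b_{j+1},\dots,b_r).
\]
Then~\eqref{eq:lac} is a semi-algebraic relation $E_j$ on the $(r+2)$-tuple
\[
(a_1,\dots,a_j,x,x',b_{j+1},\dots,b_r).
\]
Split $X$ into a large constant number of nearly equal, ordered parts. By the same-type lemma we can shrink them by a constant factor so that each $E_j$ is constant on the product of any $r+2$ parts, taken in increasing order. By Ramsey's theorem we can keep a long sequence of parts on which these constant values do not depend on the chosen parts.

We claim that each $E_j$ is true. Take one representative from each part. Use the first $j-1$ of them as $a_1,\dots,a_{j-1}$ and the last $r-j-1$ as $b_{j+2},\dots,b_r$. Modulo the span of these $r-2$ vectors, the other representatives are distinct points of a projective line. Choose an affine coordinate that is finite at all of them. By the Erd\H{o}s--Szekeres theorem, $2M+2$ of them form a monotone sequence.

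For four terms $t_1,t_2,t_3,t_4$ of this sequence, in order, playing the roles of $a_j,x,x',b_{j+1}$, the relation $E_j$ reads
\[
\frac{t_3-t_1}{t_2-t_1}\cdot\frac{t_4-t_2}{t_4-t_3}\ge M.
\]
Both factors exceed $1$. The shortest gap between consecutive terms has at least $M$ other gaps on one side. If they come after it, take $t_1,t_2$ to be its ends and $t_3,t_4$ to be the last two terms. Then the first factor is at least $M$. The other case is symmetric. This proves the claim.

Now choose the $a_i$ from the first $r-1$ parts and the $b_i$ from the last $r-1$ parts, and let the $X_i$ be $K$ of the parts in between. By genericity the $\xi_j$ have no zeros on them. The $\xi_j$ are independent because $\xi_j(a_i)=0$ for $i<j$, while $\xi_j(a_j)\ne0$ for $j<r$ and $\xi_r\ne0$.
\end{proof}

Below, an \defn{arrangement} is a finite set of linear hyperplanes in the space of linear forms on $\RR^r$. Its \defn{chambers} are the components of the complement.

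\begin{lemma}\label{lem:level}
Let $k=2^b$ with $b\ge1$, and let $w=r^2(2b)^r$. There is a $c\in(0,1)$ such that every generic $X\subset\RR^r$ with $|X|\ge1/c$ admits
\begin{itemize}
\item disjoint subsets $X_1,\dots,X_k$ of size at least $c|X|$,
\item an essential arrangement of at most $2r^2k$ hyperplanes, and
\item at most $w$ nonnegative functions on $\bigcup X_i$, called \defn{weights},
\end{itemize}
with the following property. For each chamber $\sigma$, at most $r$ indices are designated \defn{near}, the others are \defn{far}, and:
\begin{enumerate}[label=(\roman*)]
\item no $y\in\sigma$ has a zero on $X_h$ if $h$ is far;
\item for each near $i$, some weight $u$ is positive on $X_i$, vanishes on $X_h$ for all other near $h$, and satisfies
\begin{equation}\label{eq:low}
|y(x')|\,u(x)\le|y(x)|\,u(x')
\end{equation}
for all $y\in\sigma$, $x'\in X_i$ and $x\in X_h$ with $h\ne i$.
\end{enumerate}
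\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lac} with $M=2r$ and $K$ large, and group the sets into consecutive triples. Call the middle set of the $i$-th triple $X_i$, and pick points $s_i^-$ and $s_i^+$ from its first and last set. For each pair $j<j'$, put
\[
\alpha_i=\log|\xi_{j'}/\xi_j|(s_i^-),\qquad\beta_i=\log|\xi_{j'}/\xi_j|(s_i^+),
\]
omitting the pair from the notation. Applying the Erd\H{o}s--Szekeres theorem once for each pair, we keep $2k$ triples on which every sequence $\beta_i-\alpha_i$ is monotone. Then we discard every second triple and renumber.

If the sequence for the pair $j<j'$ is nondecreasing, then
\begin{equation}\label{eq:sep}
\alpha_h-\beta_i\ge\beta_i-\alpha_i+2\log(2r)\qquad\text{for }i<h.
\end{equation}
Indeed, between $\beta_i$ and $\alpha_h$ lies a discarded interval of length at least $\beta_i-\alpha_i$, at distance at least $\log(2r)$ from both. In this case define $u_{jj'}=e^{-\alpha_h/2}|\xi_{j'}|$ on $X_h$. If the sequence is nonincreasing, define $u_{jj'}=e^{\beta_h/2}|\xi_j|$ on $X_h$. Reversing the order of the triples and of the coordinates exchanges the two cases, so we will only treat the first.

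Write $y=\sum_j\lambda_j\xi_j$. The arrangement consists of the hyperplanes $\lambda_j=0$ and $\lambda_j\xi_j(s)=\pm\lambda_{j'}\xi_{j'}(s)$, for $j<j'$ and $s=s_i^\pm$. Fix a chamber $\sigma$ and $y\in\sigma$. At each point $s_i^\pm$, a unique \defn{dominant} index $j$ maximizes $|\lambda_j\xi_j|$, and this index depends only on $\sigma$. By~\eqref{eq:lac} it is nondecreasing along $s_1^-,s_1^+,s_2^-,\dots$. Call $i$ near if the dominant indices at $s_i^-$ and $s_i^+$ differ. There are fewer than $r$ near indices.

If $h$ is far, then by~\eqref{eq:lac} one term of $y$ is at least $2r$ times each other term throughout $X_h$. So
\begin{equation}\label{eq:far}
|y(x)|\ge\tfrac12\max_l|\lambda_l\xi_l(x)|\qquad\text{for }x\in X_h,
\end{equation}
which gives (i).

Let $i$ be near, with dominant indices $j$ at $s_i^-$ and $j'>j$ at $s_i^+$. Let $x'\in X_i$. For $l\le j'$,
\[
|\lambda_l\xi_l/\xi_{j'}|(x')\le|\lambda_l\xi_l/\xi_{j'}|(s_i^-)\le|\lambda_j|e^{-\alpha_i}.
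\]
For $l>j'$, comparison with $s_i^+$ shows that the $l$-th term at $x'$ is smaller than the $j'$-th. Therefore
\[
|y(x')|/u_{jj'}(x')\le r|\lambda_j|e^{-\alpha_i/2}.
\]
Now let $h$ be far and $x\in X_h$. If $h<i$, use~\eqref{eq:far} with $l=j$, together with $|\xi_j(x)|\ge e^{-\beta_h}|\xi_{j'}(x)|$. If $h>i$, use it with $l=j'$, together with $|\lambda_{j'}|\ge e^{-\beta_i}|\lambda_j|$, which is dominance at $s_i^+$. In both cases
\[
|y(x)|/u_{jj'}(x)\ge\tfrac12|\lambda_j|e^{\alpha_h/2-\beta_{\min(i,h)}}.
\]
By~\eqref{eq:sep}, this is at least $r|\lambda_j|e^{-\alpha_i/2}$. So $u_{jj'}$ satisfies~\eqref{eq:low} for all far $h$.

It remains to remove the other near indices. Label the indices by binary words of length $b$. The weights are the functions $u_{jj'}$, restricted to those $X_h$ whose labels satisfy $r$ conditions, not necessarily distinct, that each prescribe one digit. There are at most $w$ of them. One choice of conditions keeps $i$ and excludes all other near indices.
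\end{proof}

\begin{lemma}\label{lem:iterate}
Let $k,w,c$ be as in Lemma~\ref{lem:level}, and let $\ell\ge0$ and $s\ge1$ be integers. Every generic $X$ with $|X|\ge c^{-\ell}s$ admits
\begin{itemize}
\item a subset $Y$, partitioned into $s$ \defn{classes} of size $k^\ell$,
\item an arrangement of at most $4r^2k^\ell$ hyperplanes, essential if $\ell\ge1$, and
\item for each class, $w^\ell$ nonnegative vectors in $\RR^Y$ supported on it,
\end{itemize}
with the following property. For each chamber $\sigma$ there is a set $Z\subseteq Y$, with at most $r^\ell$ points in each class, such that:
\begin{enumerate}[label=(\roman*)]
\item no $y\in\sigma$ has a zero on $Y\setminus Z$;
\item for each $z\in Z$, one of the vectors $g$ satisfies $Z\cap\supp g=\{z\}$ and
\begin{equation}\label{eq:inv}
|y(z)|\,g(x)\le|y(x)|\,g(z)\qquad\text{for all }y\in\sigma,\ x\in Y.
\end{equation}
\end{enumerate}
\end{lemma}

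\begin{proof}
For $\ell=0$, take any $s$ points, the empty arrangement, the unit vectors and $Z=Y$.

For $\ell\ge1$, apply Lemma~\ref{lem:level} to $X$, and the case $\ell-1$ to each $X_i$. This gives subsets $Y_i$, with vectors $g^i_{a,e}$, where $a\le s$ indexes the class and $e\le w^{\ell-1}$. Put $Y=\bigcup Y_i$, and let its $a$-th class be the union of the $a$-th classes. Take the union of all the arrangements. It has at most $2r^2(k+k^2+\dots+k^\ell)$ hyperplanes.

For each weight $u$ and each pair $(a,e)$, define
\[
g=\sum_i\theta_i\,g^i_{a,e},
\]
where $\theta_i$ is the largest number with $\theta_ig^i_{a,e}\le u$ on $Y_i$. If $g^i_{a,e}=0$ we put $\theta_i=0$. Adding zero vectors if needed, we get $w^\ell$ vectors per class.

A chamber $\sigma$ lies in one chamber of each constituent arrangement. It therefore determines near indices and sets $Z_i\subseteq Y_i$. Let $Z$ be the union of the $Z_i$ over the near $i$. The bound on its size and property (i) follow from the two lemmas.

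Let $z\in Z_i$ with $i$ near. Take the $g$ built from the vector $g^i_{a,e}$ assigned to $z$ and the weight $u$ assigned to $i$. Then $\theta_i>0$ and $Z\cap\supp g=\{z\}$. For $x\in Y_i$, inequality~\eqref{eq:inv} holds by induction. By the maximality of $\theta_i$, there is an $x'\in Y_i$ with $g(x')=u(x')>0$. For $x\in\supp g\setminus Y_i$, induction, \eqref{eq:low} and $g\le u$ give
\[
\frac{|y(z)|}{g(z)}\le\frac{|y(x')|}{g(x')}=\frac{|y(x')|}{u(x')}\le\frac{|y(x)|}{u(x)}\le\frac{|y(x)|}{g(x)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $k=2^b$ so large that $k\ge(2r)^3$ and $w\le k^{1/6}$. For $\ell\ge1$, put $T=k^\ell$ and $s=T^{2r}$. We claim that the set $Y$ of Lemma~\ref{lem:iterate} satisfies
\begin{equation}\label{eq:save}
\xc(Y)=O\bigl(|Y|\,T^{-1/6}\bigr).
\end{equation}

Inequality~\eqref{eq:inv} controls one point of $Z$ at a time. To control their sum we use a Kautz--Singleton code~\cite{KS}. Let $p$ be a prime in $[T^{1/3},2T^{1/3}]$, so that $p\ge2r^\ell$. Label the points $x$ of each class by distinct polynomials $F_x$ over $\FF_p$ of degree at most two. For each vector $g$ of Lemma~\ref{lem:iterate} and $a,e\in\FF_p$, let $g^{a,e}$ be the restriction of $g$ to $\{x:F_x(a)=e\}$. These restrictions form a family $\mathcal F$ of size at most $sw^\ell p^2\le4sT^{5/6}$.

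The cone of forms that are nonnegative on $Y$ is full-dimensional. It is therefore covered by the closures of the chambers that meet its interior. Let $\sigma$ be one of them. By (i), every $y\in\sigma$ is positive on $Y\setminus Z$. For $z\in Z$, with $g$ as in (ii), put
\[
h_z=\frac1{p\,g(z)}\sum_{a\in\FF_p}g^{a,F_z(a)}.
\]
Then $h_z(z)=1$, and $h_z$ vanishes on the rest of $Z$ and outside the class of $z$. Two labels agree at no more than two points, so $h_z(x)\le2g(x)/(p\,g(z))$ for $x\ne z$.

Hence the remainder of any $y\in\sigma$ vanishes on $Z$. For $x\notin Z$, inequality~\eqref{eq:inv} gives
\[
\sum_{z\in Z}|y(z)|\,h_z(x)\le\frac{2r^\ell}{p}\,y(x)\le y(x).
\]
So the remainders are nonnegative on $\sigma$, and by continuity on its closure. This closure is a pointed cone, and we apply Lemma~\ref{lem:share} to its extreme rays. The arrangement has $O(T)$ hyperplanes, hence $O(T^r)$ chambers and $O(T^r)$ rays. In total we add $O(T^{2r})=O(s)$ remainders to $\mathcal F$. Since $|Y|=sT$, this proves~\eqref{eq:save}.

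Given $n$ points with $n$ large, let $\ell$ be the largest integer with $(k^{2r}/c)^\ell\le\sqrt n$. Then $T\ge n^\delta/k$ for some $\delta>0$ that depends only on $d$. As long as at least $\sqrt n$ points remain, Lemma~\ref{lem:iterate} supplies a set $Y$ satisfying~\eqref{eq:save}, which we remove. By \ref{G2}, the extension complexity is $O(n^{1-\delta/6}+\sqrt n)$.
\end{proof}

\end{document}
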